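\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\one}{\mathbf{1}}

\title{Self-similar blow-up profiles of the wave kinetic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nonlinear eigenvalue problem for self-similar blow-up in the isotropic wave kinetic equation of the cubic Schr\"odinger equation. We split it into an eigenvalue problem for a family of linear operators with positive resolvents, which selects the similarity exponent, and a fixed point problem. In every dimension $d\ge4$ we obtain a classical positive profile which is bounded at the origin and is asymptotic to a multiple of $\omega^{-\nu}$, where $(d-1)/2<\nu<d/2$. In dimension three we construct a bounded positive profile as well, and show that it has the expected tail provided that it decays faster than the Rayleigh--Jeans spectrum. This last property is left open.
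\end{abstract}

\section{Introduction of the problem}

Once a nonlinear evolution equation is known to form singularities, a basic task is to find exact solutions which display the mechanism. The example treated here is the wave kinetic equation
\begin{equation}\label{wke}
\begin{split}
\partial_tn_1=\iiint&\big[(n_1+n_2)n_3n_4-(n_3+n_4)n_1n_2\big]\,\delta(\xi_1+\xi_2-\xi_3-\xi_4)\\
&\times\delta(|\xi_1|^2+|\xi_2|^2-|\xi_3|^2-|\xi_4|^2)\,d\xi_2\,d\xi_3\,d\xi_4,
\end{split}
\end{equation}
where $n_i=n(t,\xi_i)$ and $\xi_i\in\mathbb R^d$. Deng and Hani \cite{DH} derived it from the cubic Schr\"odinger equation in every dimension $d\ge3$. It also describes a Bose gas at large occupation numbers, and its blow-up is the kinetic picture of the onset of condensation.

Earlier studies of the blow-up concern $d=3$. Svistunov \cite{Sv}, Semikoz and Tkachev \cite{ST}, and Lacaze, Lallemand, Pomeau and Rica \cite{LLPR} proposed that it is self-similar of the second kind. This means that the exponent is not fixed by a conservation law, but solves a nonlinear eigenvalue problem; see also \cite{Sp}. Computations give values between $1.22$ and $1.24$ \cite{ST,LLPR,SGMN}. Escobedo and Vel\'azquez \cite{EV} proved that blow-up occurs. The existence of a self-similar profile has remained open, as noted in \cite{SGMN} and, in 2026, in \cite[Section 4.2]{EV26}. Related existence results concern simpler equations: differential models \cite{Gr}, coagulation with a diagonal kernel \cite{BNV}, and a quadratic reduction of \eqref{wke} describing long times \cite{KV}. We know of no existence result for a blow-up profile of the full collision integral in any dimension.

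Let $d\ge3$ and set
\[
\gamma=\frac d2,\qquad \nu_0=\frac{d-1}2,\qquad m=\frac{d-3}2,\qquad\rho(\omega)=\omega^{\gamma-1}.
\]
For $n=f(t,|\xi|^2)$, after a constant change of the time unit, \eqref{wke} reads $\partial_tf=\mathcal C[f]$, where
\begin{equation}\label{coll}
\rho(\omega_1)\,\mathcal C[f](\omega_1)=\iint\Phi\,\big[(f_1+f_2)f_3f_4-(f_3+f_4)f_1f_2\big]\,d\omega_3\,d\omega_4 .
\end{equation}
Here $\omega_2=\omega_3+\omega_4-\omega_1$ and all $\omega_i>0$. The kernel $\Phi$ is computed in the Appendix; for $d=3$ it is $\min_i\sqrt{\omega_i}$. If $\nu>\nu_0$ and $p=1/(2\nu-d+1)$, the function
\begin{equation}\label{ansatz}
f(t,\omega)=\sqrt p\,(T-t)^{-\nu p}F\big(\omega(T-t)^{-p}\big),\qquad t<T,
\end{equation}
is a solution precisely when $\nu F+\omega F'=\mathcal C[F]$. The eigenvalue problem asks for $\nu$ and $F>0$ such that
\begin{equation}\label{problem}
\nu F+\omega F'=\mathcal C[F],\qquad 0<F(0)<\infty,\qquad 0<\lim_{\omega\to\infty}\omega^\nu F(\omega)<\infty.
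\end{equation}
With $g=\rho F$, $Q(g)=\rho\,\mathcal C[F]$ and $c=\gamma-\nu$, the equation becomes the steady state problem
\begin{equation}\label{steady}
0=-(\omega g)'+Q(g)+cg.
\end{equation}

Our starting point is the method of Calsina and Farkas \cite{CF} for structured population models. They freeze the nonlinearity, require the spectral bound of the resulting linear operator to vanish, and look for a fixed point of the map which returns the normalised positive eigenvector. We read \eqref{steady} as a size-structured model with growth rate $\omega$. The unknown $c$ shifts the spectral bound, so the vanishing of that bound determines the exponent. Fixed point methods have also produced self-similar solutions of coagulation equations \cite{EMR,FL}, in situations where the exponent is known in advance.

Two difficulties arise when the truncations needed for this argument are removed. First, $Q$ vanishes on Dirac masses, so the usual convexity estimates do not exclude tall narrow peaks. Second, the limit might decay only like $\omega^{-\nu_0}$, the power left invariant by the scaling of \eqref{steady}. For $d\ge4$ one observation removes both. Pairs of waves of comparable high frequency amplify all much lower frequencies, at a rate whose contributions from different octaves add up. In a steady state this rate must be bounded, so the amplitudes of the octaves are square summable. For $d=3$ the rate vanishes identically. We then overcome the first difficulty by a reflection argument, but not the second.

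In Section 2 we collect estimates for the collision operator. In Section 3 we solve a truncated problem and bound its solutions uniformly. In Section 4 we pass to the limit. Theorem \ref{main} solves \eqref{problem} for every $d\ge4$, and Theorem \ref{three} contains the partial result for $d=3$.

\section{General results}

Throughout, $C$ denotes constants depending only on $d$, unless another dependence is indicated. For $g\ge0$ we write
\[
f=g/\rho,\qquad\psi_r(\omega)=(r-\omega)_+,\qquad N(r)=\int_0^rg,\qquad P(r)=\int\psi_r\,g,
\]
so that $P'=N$. We also put $\bar f(\omega)=\min\{1,\omega^{-\nu_0}\}$.

\subsection{The collision operator on ordered triples}

The four frequencies in a collision can be listed as $x$, $x+A$, $x+B$, $x+A+B$ with $A,B\ge0$. Then $\Phi=x^{\gamma-1}\Psi(x;A,B)$, where $\Psi$ is continuous on $[0,\infty)^3$, symmetric in $A,B$, and homogeneous of degree $2m$. For $0<x<y<z$ let
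\[
z_\pm=z\pm(y-x),\qquad w=x+y-z,
\]
and define
\begin{gather*}
K_1=\frac{\Psi(x;y-x,z-x)}{(yz)^{\gamma-1}},\qquad K_2=\frac{\Psi(x;y-x,z-y)}{(yz)^{\gamma-1}},\qquad k=K_1-K_2,\\
K_3=\frac{w^{\gamma-1}\Psi(w;z-y,z-x)}{(xyz)^{\gamma-1}}\,\one_{\{w>0\}}.
\end{gather*}
These kernels are homogeneous of degree $-1$, and $K_1,K_2,k$ extend to $x=0$. The next lemma is proved in the Appendix.

\begin{lemma}\label{kernel}
\begin{enumerate}
\item[(a)] We have $0\le K_2\le K_1\le C(yz)^{-1/2}$ and $K_3\le C(yz)^{-1/2}$. If $y\ge2x$, then $K_1\ge C^{-1}(yz)^{-1/2}$.
\item[(b)] We have $k\le Cy^{1/2}z^{-3/2}$ and $|k(x,y,z)-k(0,y,z)|\le C(x/y)^{1/4}z^{-1}$.
\item[(c)] For $0\le r<x<y$ we have $\Psi(r;x-r,y-r)>0$ and
\[
|\Psi(r;x-r,y-r)-(xy)^m|\le C(r/x)^{1/2}(xy)^m.
\]
\item[(d)] If $d=3$, then $\Psi\equiv1$ and $k\equiv0$. If $d\ge4$, there are $\eta,\kappa\in(0,1)$ such that $k\ge\kappa/y$ whenever $x\le\eta y$ and $y\le z\le(1+\eta)y$.
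\end{enumerate}
\end{lemma}

Let $g$ be bounded with compact support in $(0,\infty)$. The symmetries of $\Phi$ give
\[
\int\varphi\,Q(g)=\iiint\Phi f_1f_2f_3\,(\varphi_3+\varphi_4-\varphi_1-\varphi_2)\,d\omega_1\,d\omega_2\,d\omega_3.
\]
Order $\omega_1,\omega_2,\omega_3$ as $x<y<z$. The cases $\omega_3=x,y,z$ produce the kernels $K_1,K_2,K_3$, respectively. With $d\Gamma=2g(x)g(y)g(z)\,dx\,dy\,dz$ on $\{x<y<z\}$, we obtain
\begin{equation}\label{weak}
\int\varphi\,Q(g)=\int G_\varphi\,d\Gamma,\qquad G_\varphi=K_2\Delta_0\varphi+k\Delta_1\varphi+K_3\Delta_3\varphi,
\end{equation}
where
\begin{align*}
\Delta_0\varphi&=\varphi(z_+)+\varphi(z_-)-2\varphi(z),\\
\Delta_1\varphi&=\varphi(x)+\varphi(z_+)-\varphi(y)-\varphi(z),\\
\Delta_3\varphi&=\varphi(w)+\varphi(z)-\varphi(x)-\varphi(y).
\end{align*}
For $d=3$ this formula and its positivity on convex functions are due to Lu \cite{Lu} and Escobedo and Vel\'azquez \cite{EV}; see \cite{StT} for other dispersion relations. We set $D(r)=\int G_{\psi_r}\,d\Gamma$.

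\begin{lemma}\label{convex}
If $\varphi$ is convex, the three terms of $G_\varphi$ are non-negative and $G_\varphi\ge K_1\Delta_0\varphi+K_3\Delta_3\varphi$. If $\varphi$ is Lipschitz, then $|G_\varphi|\le C\operatorname{Lip}\varphi$. Moreover,
\begin{equation}\label{far}
K_2\one_{\{z_-<r\}}+K_3\one_{\{w<r\}}\le Cr^{-1}G_{\psi_{10r}}\qquad\text{for }z>20r.
\end{equation}
\end{lemma}

\begin{proof}
Convexity gives $\Delta_1\varphi\ge\Delta_0\varphi\ge0$ and $\Delta_3\varphi\ge0$. Each difference is at most $2y\operatorname{Lip}\varphi$ in modulus; for $\Delta_3$ note that $z-y<x$ when $w>0$. Lemma \ref{kernel}(a) then gives the second claim.

Let $z>20r$ and $\psi=\psi_{10r}$. If $z_-<r$, then $\Delta_0\psi\ge9r$. If $0<w<r$, then $y>10r$ and $\Delta_3\psi=\psi(w)-\psi(x)$. This is at least $r$ when $x\ge2r$. When $x<2r$ we have $z_-<4r$, so $\Delta_0\psi\ge6r$, and $K_3\le CK_1$ by Lemma \ref{kernel}(a).
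\end{proof}

\subsection{Pointwise estimates}

Let $\pi$ be one of $x,y,z,z_\pm,w$. We denote by $[K]_\pi(r)$ the density at $r$ of the image of $K\,d\Gamma$ under $\pi$. It is a double integral over the section $\{\pi=r\}$. Formula \eqref{weak} says that
\begin{equation}\label{split}
Q(g)=ag+\rho b+E,
\end{equation}
where $ag=[k]_x$ and $\rho b=[K_3]_w$, that is,
\begin{align*}
a(r)&=2\iint_{r<y<z}k(r,y,z)g(y)g(z)\,dy\,dz,\\
b(r)&=2\iint_{r<x<y}\Psi(r;x-r,y-r)f(x)f(y)f(x+y-r)\,dx\,dy,
\end{align*}
and
\[
E=[K_2]_{z_+}+[K_2]_{z_-}-2[K_2]_z+[k]_{z_+}-[k]_y-[k]_z+[K_3]_z-[K_3]_x-[K_3]_y.
\]
We take \eqref{split} as the definition of $Q(g)$ whenever its terms converge. After linear changes of variables, \eqref{coll} consists of the same terms together with $\pm[K_2]_x$ and $\pm[K_2]_y$, which cancel. Hence $Q(g)=\rho\,\mathcal C[f]$, with \eqref{coll} absolutely convergent, if also $\int\omega^{-1/2}g<\infty$. Let $E^*$ be the sum of the moduli of the nine terms of $E$.

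\begin{lemma}\label{pointwise}
\begin{enumerate}
\item[(a)] If $g(\omega)\le M\omega^{-1/2}\max\{1,r/\omega\}^{1/5}$ for all $\omega$, then $\rho(r)b(r)+E^*(r)\le CM^3r^{-1/2}$.
\item[(b)] If $f\le M\bar f$, then $b(r)\le CM^3$ and $E^*(r)\le CM^3r\rho(r)$ for $r\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be the majorant of $g$ in (a) or (b), and let $H(r)=\int_0^rh$. Values of $h$ at comparable points are comparable. Put
\begin{gather*}
I_1=h(r)r^{-1/2}\int_0^{2r}y^{-1/2}h(y)H(y)\,dy,\qquad I_2=H(r)\int_r^\infty\frac{h(y)^2}y\,dy,\\
I_3=h(r)H(r)r^{1/2}\int_r^\infty z^{-3/2}h(z)\,dz.
\end{gather*}
In the terms with $\pi=z$ or $z_+$, in $[K_3]_y$, and in the part $y<r$ of $[K_2]_{z_-}$, we have $r/2\le z\le2r$. By Lemma \ref{kernel}(a) they are at most $CI_1$. In the rest of $[K_2]_{z_-}$ we have $x<r<y<z<2y$, and in $[K_3]_x$ we have $r<y<z<y+r$. Both are at most $CI_2$. Lemma \ref{kernel}(b) gives $[k]_y\le CI_3$. Finally, Lemma \ref{kernel}(c) gives
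\[
b(r)\le C\iint_{r<x<y}(xy)^m\,\frac{h(x)}{\rho(x)}\Big(\frac{h(y)}{\rho(y)}\Big)^2dx\,dy.
\]
In case (a), scaling reduces to $r=1$, where all four integrals converge. In case (b) the last integral converges for $r=0$, and $I_1,I_2,I_3$ are bounded by $CM^3\rho(r)$ times $r^{2\gamma-1}$, $r$ and $r^{\gamma-1/2}$, respectively.
\end{proof}

The function $a$ is the amplification rate mentioned in the Introduction. For $d\ge4$ set
\[
q=1+\eta,\qquad u_j=q^{-j/2}\int_{q^j}^{q^{j+1}}g,\quad j\in\mathbb Z.
\]
By Lemma \ref{kernel}(b) and Young's inequality,
\begin{equation}\label{abound}
a(r)\le C\iint_{r<y<z}y^{1/2}z^{-3/2}g(y)g(z)\,dy\,dz\le C\sum_{q^{j+1}>r}u_j^2.
\end{equation}
If $f\le C\bar f$, then $\int_y^\infty z^{-1}g(z)\,dz\le Cy^{-1/2}$. The two bounds in Lemma \ref{kernel}(b) therefore give
\begin{equation}\label{aholder}
\begin{split}
&\iint_{y<z}\big|k(r,y,z)\one_{\{y>r\}}-k(0,y,z)\big|\,g(y)g(z)\,dy\,dz\\
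&\qquad\le C\int_0^\infty(r/y)^{1/4}y^{-1/2}\rho(y)\bar f(y)\,dy\le Cr^{1/4}.
\end{split}
\end{equation}

\section{Fixed point problem formulated on a bounded interval}

Let $0<\varepsilon\le1/4$ and $R=1/\varepsilon$. In this section functions on $[\varepsilon,R]$ are extended by zero, and $\Phi$ is multiplied by $\one_{\{\min_i\omega_i\ge\varepsilon\}}$. In \eqref{weak} this only replaces $K_3$ by $K_3\one_{\{w\ge\varepsilon\}}$, so the results of Section 2 still apply for $r\ge\varepsilon$. The numbers $a(0)$ and $b(0)$ are defined by the formulas following \eqref{split}. Constants are independent of $\varepsilon$.

\subsection{The linear operators and their eigenvectors}

We use the strong form of the Krein--Rutman theorem, see \cite[Theorem 19.3]{De}.

\begin{theorem}\label{KR}
Let $L$ be a compact linear operator on $C[\varepsilon,R]$ which maps every non-zero non-negative function to a strictly positive one. Then its spectral radius is a positive simple eigenvalue with a strictly positive eigenvector, and no other eigenvalue has a non-negative eigenvector.
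\end{theorem}

For $g$ in the closed convex set $\mathcal K=\{g\in C[\varepsilon,R]:0\le g\le\rho\}$ define
\begin{gather*}
\mu_g(\omega_1)=\frac1{\rho(\omega_1)}\iint\Phi f_2(f_3+f_4)\,d\omega_3\,d\omega_4,\\
J_gh(\omega_1)=\iint\Phi(f_1+f_2)f_4\,\frac{h(\omega_3)}{\rho(\omega_3)}\,d\omega_3\,d\omega_4.
\end{gather*}
Then $Q(g)=J_gg-\mu_gg$ on $[\varepsilon,R]$. The function $\mu_g\in L^\infty$ and the positive operator $J_g:L^1\to L^\infty$ are bounded uniformly on $\mathcal K$ and depend continuously on $g$. Let
\[
\mathcal A_gh=-(\omega h)'-\mu_gh+J_gh,
\]
acting on Lipschitz functions which satisfy the renewal condition
\begin{equation}\label{renewal}
\varepsilon h(\varepsilon)=\varepsilon^{d+1}\int_\varepsilon^Rh.
\end{equation}

\begin{proposition}\label{fixed}
There are $c\in\mathbb R$ and a positive Lipschitz function $g$ which satisfy \eqref{steady} almost everywhere on $[\varepsilon,R]$, the condition \eqref{renewal}, and $\max f=1$.
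\end{proposition}

\begin{proof}
Fix $g\in\mathcal K$ and put $U(\omega)=\exp(-\int_\varepsilon^\omega(\lambda+\mu_g(t))\,dt/t)$. The equation $(\lambda-\mathcal A_g)h=v$ reads
\[
\omega h(\omega)=U(\omega)\,\varepsilon^{d+1}\int_\varepsilon^Rh+\int_\varepsilon^\omega\frac{U(\omega)}{U(t)}\,(J_gh+v)(t)\,dt.
\]
For large $\lambda$ it is uniquely solvable by a Neumann series of positive operators in $L^1$. The solution operator maps $C[\varepsilon,R]$ boundedly into the Lipschitz functions. If $0\ne v\ge0$, the first term makes $h$ strictly positive. By Theorem \ref{KR}, $\mathcal A_g$ has exactly one non-negative eigenvector $\mathcal T(g)$ with $\max\mathcal T(g)/\rho=1$. It is strictly positive, and we denote its eigenvalue by $s(\mathcal A_g)$.

Write $h=\mathcal T(g)$ and $s=s(\mathcal A_g)$. Integration gives $s\le\varepsilon^{d+1}+\|J_g\|_{L^1\to L^1}$. On the other hand $(\omega h)'\ge-(s+\|\mu_g\|_\infty)h$, so \eqref{renewal} implies
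\[
1\ge\varepsilon^{d+1}\int_\varepsilon^R(\omega/\varepsilon)^{-s-\|\mu_g\|_\infty}\,\frac{d\omega}\omega .
\]
Thus $s$ is bounded on $\mathcal K$, and $\mathcal T(\mathcal K)$ is uniformly Lipschitz. If $g_n\to g$, every limit point of $\mathcal T(g_n)$ is a normalised non-negative eigenvector of $\mathcal A_g$, so it equals $\mathcal T(g)$. Hence $\mathcal T:\mathcal K\to\mathcal K$ is continuous with relatively compact range, and Schauder's theorem provides a fixed point $g$. Choose $c$ so that $s(\mathcal A_g)+c=0$.
\end{proof}

For the rest of the section $(g,c)$ is such a solution. Put
\[
\iota=\varepsilon g(\varepsilon)=\varepsilon^{d+1}N(R).
\]
Since $g\le\rho$, we have $\iota\le\varepsilon^{\gamma+1}$ and $f(\varepsilon)\le\varepsilon$. Beyond $R$ the operator $Q(g)$ consists of gain terms only, so the measure $\Theta=Rg(R)\delta_R+Q(g)\one_{(R,\infty)}\,d\omega$ is non-negative. For Lipschitz $\varphi$, \eqref{steady} and \eqref{weak} give
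\begin{equation}\label{test}
\int G_\varphi\,d\Gamma+\iota\varphi(\varepsilon)=-\int\omega\varphi'g-c\int\varphi g+\int\varphi\,d\Theta.
\end{equation}
Taking $\varphi=1$ shows that $\Theta$ has mass $\iota+cN(R)$. In particular $c\ge-\varepsilon^{d+1}$. Taking $\varphi=\psi_r$ gives
\begin{equation}\label{Peq}
rP'(r)-(1+c)P(r)=\iota(r-\varepsilon)+D(r),\qquad\varepsilon\le r\le R.
\end{equation}

\subsection{Bounds obtained from the renewal condition}

The inflow at $\varepsilon$ is small, but only polynomially so. It therefore cannot be amplified at a large rate over the whole interval $[\varepsilon,1]$.

\begin{lemma}\label{seed}
We have $c\le C$. If $d\ge4$, then $\sum_ju_j^2\le C$, and consequently $a\le C$ and $N(r)\le C\sqrt r$ for all $r$.
\end{lemma}

\begin{proof}
Let $\alpha=0$ if $d=3$, and $\alpha=\kappa q^{-1}\sum_{q^j\ge1/\eta}u_j^2$ if $d\ge4$. We claim that $D(r)\ge\alpha P(r)$ for $r\le1$. For $d\ge4$, keep only the triples with $x<r$ and with $y,z$ in the same interval $[q^j,q^{j+1}]$, where $q^j\ge1/\eta$. On them $\Delta_1\psi_r=\psi_r(x)$ and $k\ge\kappa q^{-j-1}$, by Lemma \ref{kernel}(d). The claim follows from Lemma \ref{convex}.

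By \eqref{Peq}, $P'\ge\iota(1-\varepsilon/r)$, so $P(2\varepsilon)\ge(1-\log2)\varepsilon^{d+2}N(R)$. Also $rP'\ge(1+c+\alpha)P$ on $[2\varepsilon,1]$. Hence
\[
N(R)\ge P(1)\ge(2\varepsilon)^{-(1+c+\alpha)}(1-\log2)\,\varepsilon^{d+2}N(R),
\]
which gives $c+\alpha\le C$. The remaining indices $j$ are controlled by $g\le\rho$, and the bound on $a$ follows from \eqref{abound}.
\end{proof}

\subsection{Intermezzo: exclusion of peaks in dimension three}

The next lemma is needed only for $d=3$. A tall peak has to be held in place against the drift. However, to leading order, collisions move mass symmetrically about the peak.

\begin{lemma}\label{peak}
Let $d=3$. For all sufficiently small $\varepsilon$ we have $N(r)\le C\sqrt r$ for all $r$.
\end{lemma}

\begin{proof}
Suppose that $S=\max_rN(r)/\sqrt r\to\infty$ along a sequence $\varepsilon\to0$. The maximum is attained at some $r_0\le R$, and $r_0\ge S$ because $g\le\sqrt\omega$. Replace $g$ by $\sqrt{r_0}\,g(r_0\,\cdot)$. Then $N(r)\le S\sqrt r$ and $N(1)=S$. Identity \eqref{test} persists, with the endpoints divided by $r_0$ and with $\iota\le1$. Since $|c|\le C$, we have $\Theta([0,100])\le CS$. Thus
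\begin{equation}\label{scaled}
\Big|\int G_\varphi\,d\Gamma+\int\omega\varphi'g\Big|\le CS\|\varphi\|_\infty\qquad\text{if }\operatorname{supp}\varphi\subset[0,100].
\end{equation}
With $\varphi_0=(100-\omega)_+^2$ it follows that
\begin{equation}\label{diss}
\int(G_{\varphi_0}+G_{\psi_{20}})\,d\Gamma\le CS.
\end{equation}
For $z\le50$ we have
\[
G_{\varphi_0}=2K_1(y-x)^2+2K_3(z-x)(z-y),
\]
where $K_1=(yz)^{-1/2}$ and $K_3=(w/x)^{1/2}K_1$ above the cut-off.

Along a subsequence, $g/S$ converges vaguely to a measure $g_\infty$ with $g_\infty([0,r))\le\sqrt r$ and $g_\infty([0,1])\ge1$. Suppose its support contained two points $r_1<r_2$ of $(0,41)$. Triples with $x$ near $r_1$ and $y,z$ near $r_2$ would then contribute a positive multiple of $S^3$ to \eqref{diss}, which is impossible. Hence $g_\infty=\delta_1$ on $[0,41)$.

Fix $0<s<1/8$ and $0<\delta<s/10$, and let $I_\delta=(1-\delta,1+\delta)$. Below, $C$ is independent of $s$ and $\delta$, and we work far enough along the sequence. Every fixed neighbourhood of $1$ carries mass at least $S/2$. We apply \eqref{diss} to three sets of triples.
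\begin{itemize}
\item The set $x\le1-\delta$, $y,z\in I_{\delta/2}$ gives $\int_0^{1-\delta}g\le C\delta^{-2}/S$.
\item The set $x,y\in I_{\delta/2}$, $1+\delta\le z\le3/2$ gives $\int_{1+\delta}^{3/2}g\le C\delta^{-2}/S$.
\item The set $x\in I_{1/4}$, $y,z\in[3/2,40]$ gives $\int_{3/2}^{40}g\le C$.
\end{itemize}
Therefore
\begin{equation}\label{outside}
\int_{[0,40]\setminus I_\delta}g\le C.
\end{equation}

Now let $\chi(\omega)=\min\{2s,(1+s-\omega)_+\}$. It is affine on $I_s$ and satisfies $\chi(1+t)+\chi(1-t)=2\chi(1)$ for all real $t$. By \eqref{scaled},
\begin{equation}\label{drift}
\int G_\chi\,d\Gamma\ge S/2-CsS.
\end{equation}
We bound the left side from above, distinguishing three classes of triples.

\emph{The case $z>40$.} Here $|G_\chi|\le2s(K_2\one_{\{z_-<2\}}+K_3\one_{\{w<2\}})$. By \eqref{far} and \eqref{diss} the contribution is at most $CsS$.

\emph{The case $z\le40$, with at most one of $x,y,z$ in $I_\delta$.} We have $G_\chi=0$ if $z\le1/4$. Otherwise $|G_\chi|\le Cy^{-1/2}\min\{s,y\}\le C\sqrt s$. By \eqref{outside} this class has $\Gamma$-measure at most $CS$, so it contributes at most $C\sqrt s\,S$.

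\emph{The case $z\le40$, with at least two of $x,y,z$ in $I_\delta$.} If the third point is within $s/2$ of $1$, all arguments of $\chi$ lie in $I_s$, and $G_\chi=0$. There are two other possibilities.

Suppose that $x<1-s/2$ and $y,z\in I_\delta$. The points $z_-$ and $z_+$ are within $2\delta$ of $x$ and $2-x$. The symmetry of $\chi$ gives $|\Delta_0\chi|\le6\delta$, and $|\Delta_3\chi|\le2(z-y)\le4\delta$. Hence $|G_\chi|\le C\delta K_1\le C\delta s^{-2}G_{\varphi_0}$.

Suppose that $z>1+s/2$ and $x,y\in I_\delta$. The point $w$ is within $2\delta$ of $2-z$, so $|\Delta_3\chi|\le4\delta$. Also $|\Delta_0\chi|\le4\delta$, and $\Delta_0\chi=0$ unless $z<1+2s$, in which case $K_1\le CK_3$. Hence $|G_\chi|\le C\delta K_3\le C\delta s^{-2}G_{\varphi_0}$.

By \eqref{diss} the third class contributes at most $C\delta s^{-2}S$. Thus \eqref{drift} yields $1/2\le C(\sqrt s+\delta s^{-2})$. Choosing first $s$ and then $\delta$ small gives a contradiction.
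\end{proof}

\subsection{Pointwise bounds}

We return to any $d\ge3$, with $\varepsilon$ small. We now know that $|c|\le C$, $a\le C$ and $N(r)\le C\sqrt r$. The leading terms of \eqref{origin} below appear formally, for $d=3$, in \cite{SGMN}.

\begin{lemma}\label{bounds}
On $[\varepsilon,R]$ we have $f+|\omega f'|\le C\bar f$. With $\lambda=c+a(0)-\gamma$,
\begin{equation}\label{origin}
\omega f'=\lambda f+b(0)+O(\omega^{1/4})\qquad\text{on }[\varepsilon,1],
\end{equation}
uniformly in $\varepsilon$. Moreover, $\max_{[1/C,C]}f\ge1/2$.
\end{lemma}

\begin{proof}
Integrating \eqref{steady} gives $rg(r)=\iota+cN(r)+\int G_{\one_{[0,r)}}\,d\Gamma$, and
\[
G_{\one_{[0,r)}}\le k\one_{\{x<r\}}+\big(K_2\one_{\{z_-<r\}}+K_3\one_{\{w<r\}}\big)\one_{\{z\ge r\}}.
\]
The first term contributes $\int_0^rag\le C\sqrt r$. The part $z\le20r$ of the second contributes at most
\[
Cr^{-1/2}N(20r)\int_0^{20r}y^{-1/2}N(y)g(y)\,dy\le C\sqrt r.
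\]
The part $z>20r$ is empty unless $20r<R$. In that case \eqref{far} and \eqref{Peq} bound it by $Cr^{-1}D(10r)\le CN(10r)\le C\sqrt r$. Thus $g\le C\omega^{-1/2}$. Together with $f\le1$ this gives $f\le C\bar f$. By \eqref{split},
\[
\omega f'=(c+a-\gamma)f+b+E/\rho,
\]
and Lemma \ref{pointwise} gives the bound on $f'$.

For \eqref{origin} we use \eqref{aholder} and Lemma \ref{pointwise}(b). It remains to show that $|b(r)-b(0)|\le Cr^{1/4}$ for $\varepsilon\le r\le1$. The region $x<\sqrt r$ contributes $O(\sqrt r)$ to both integrals. On $x\ge\sqrt r$, replacing the kernel by $(xy)^m$ costs $O(r^{1/4})$, by Lemma \ref{kernel}(c). For $y>x$ we have $(xy)^m\bar f(x)\bar f(y)\le\min\{1,x^{-2}\}$. Hence replacing $f(x+y-r)$ by $f(x+y)$ costs at most $Cr$ times the total variation of $f$ on $[\sqrt r,\infty)$. That variation, including the jump at $R$, is at most $C\log(2/r)$. This proves \eqref{origin}.

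Next we claim that
\[
f(r')\ge f(r)-\varepsilon-Cr'^{1/4}\qquad\text{for }\varepsilon\le r\le r'\le1.
\]
If $\lambda\ge0$, this follows from $\omega f'\ge-C\omega^{1/4}$. If $\lambda<0$, then
\[
f(r)=f(\varepsilon)(r/\varepsilon)^\lambda+b(0)\int_1^{r/\varepsilon}t^{\lambda-1}\,dt+O(r^{1/4}).
\]
The first term lies in $[0,\varepsilon]$ and the second is non-decreasing, which proves the claim.

Choose $r_*\in(0,1)$ with $Cr_*^{1/4}\le1/4$. The value $1$ is attained by $f$ at a point $r\le C$, because $f\le C\bar f$. Either $r\ge r_*$, or the claim gives $f(r_*)\ge1/2$.
\end{proof}

\section{Applications to the profile equation}

In this section the kernel is untruncated again, and constants may depend on the profile.

\subsection{Passage to the limit}

\begin{proposition}\label{limit}
Let $d\ge3$. There are $c\in[0,1/2]$ and a positive function $F\in C[0,\infty)\cap C^1(0,\infty)$, with $F+|\omega F'|\le C\bar f$, such that $g=\rho F$ solves \eqref{steady} with $Q$ given by \eqref{split}. Moreover,
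\begin{equation}\label{Plim}
rP'(r)-(1+c)P(r)=D(r)\ge0\qquad\text{for all }r>0.
\end{equation}
If $d\ge4$, then $\sum_ju_j^2<\infty$.
\end{proposition}

\begin{proof}
Take solutions from Proposition \ref{fixed} with $\varepsilon_n\to0$. By Lemma \ref{bounds} we may assume that $f_n\to F$ locally uniformly on $(0,\infty)$, where $F\not\equiv0$. We may also assume that $c_n\to c_*\ge0$ and $a_n(0)\to a_*$. Let $a,b,E$ correspond to $g=\rho F$. Fatou's lemma gives $a(0)\le a_*$, and $\sum_ju_j^2<\infty$ if $d\ge4$.

The majorants in Lemma \ref{pointwise} and \eqref{aholder} allow us to apply dominated convergence. For each $r>0$,
\[
b_n(r)\to b(r),\qquad E_n(r)\to E(r),\qquad a_n(r)-a_n(0)\to a(r)-a(0),
\]
with locally uniform bounds. Also $b_n(0)\to b(0)$. Hence $g$ solves \eqref{steady} with
\[
c=c_*+a_*-a(0)\ge0.
\]
The same majorants and \eqref{abound} show that $a,b,E$ are continuous, so $F\in C^1(0,\infty)$.

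Each negative term of $E$ is $g$ times a locally bounded function. Therefore $F$ stays positive to the right of any point where it is positive. By Lemma \ref{kernel}(c), it follows that $b(r)>0$ for all $r\ge0$. At a zero $r>0$ of $F$ the equation would give $F'(r)>0$, which is impossible. So $F>0$ on $(0,\infty)$.

Relation \eqref{origin} passes to the limit, with $\lambda=c+a(0)-\gamma$. If $\lambda\ge0$, then $\omega F'\ge b(0)/2$ near $0$, which contradicts $F\ge0$. Hence $\lambda<0$. Since $F$ is bounded,
\[
F(\omega)=\int_0^\omega(\omega/t)^\lambda\big(b(0)+O(t^{1/4})\big)\frac{dt}t\longrightarrow\frac{b(0)}{|\lambda|}>0\qquad\text{as }\omega\to0.
\]

All terms of \eqref{split} are integrable on bounded intervals. So \eqref{weak} holds for bounded $\varphi$ with bounded support, and $\varphi=\psi_r$ gives \eqref{Plim}. In particular $r^{-1-c}P(r)$ is non-decreasing. Since $P(r)\le Cr^{3/2}$, we have $c\le1/2$.
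\end{proof}

We next show that any decay beyond the scale-invariant rate forces the exact tail. Let
\[
u(\omega)=\sqrt\omega\,g(\omega)=\omega^{\nu_0}F(\omega).
\]

\begin{lemma}\label{tail}
Suppose that $u(\omega)\to0$ as $\omega\to\infty$. Then $0<c<1/2$, and there are $F_\infty,\delta>0$ such that $F(\omega)=F_\infty\omega^{c-\gamma}(1+O(\omega^{-\delta}))$ as $\omega\to\infty$.
\end{lemma}

\begin{proof}
We have $P(r)=o(r^{3/2})$, and $r^{-1-c}P$ is non-decreasing. Hence $\sigma=1/2-c$ is positive. Define
\[
v(r)=\sup_{\omega>0}u(\omega)\min\{1,\omega/r\}^{1/5}.
\]
This function is non-increasing, dominates $u$, and tends to zero. By Lemma \ref{pointwise}(a),
\begin{equation}\label{ueq}
ru'=-(\sigma-a)u+O(v^3).
\end{equation}
Here $a(r)\to0$, by \eqref{abound} if $d\ge4$ and trivially if $d=3$. Moreover, Lemma \ref{kernel}(b) gives
\[
a(r)\le C\iint_{r<y<z}\frac{u(y)u(z)}{z^2}\,dy\,dz\le C\int_r^\infty u^2\,\frac{d\omega}\omega .
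\]

Let $r$ be so large that $a\le\sigma/2$ on $[r,\infty)$. Then \eqref{ueq} gives $u(\omega)\le v(r)(r/\omega)^{\sigma/2}+Cv(r)^3$ for $\omega\ge r$. Consequently
\[
v(\Lambda r)\le v(r)\big(\Lambda^{-\min\{\sigma/2,\,1/5\}}+Cv(r)^2\big)\qquad\text{for }\Lambda\ge1.
\]
For a fixed large $\Lambda$ and all large $r$ this is at most $v(r)/2$. Thus $u=O(r^{-\theta})$ for some $\theta\in(0,1/5]$.

Any such bound implies $v=O(r^{-\theta})$ and $a=O(r^{-2\theta})$. By \eqref{ueq}, it then gives $(r^\sigma u)'=O(r^{\sigma-1-3\theta})$. If $3\theta\le\sigma$, we may replace $\theta$ by $\min\{2\theta,1/5\}$. Since $\sigma<3/5$, after finitely many steps $3\theta>\sigma$. Therefore
\[
g(r)=r^{c-1}\big(F_\infty+O(r^{-\delta})\big)
\]
for some $F_\infty\ge0$ and $\delta>0$. If $c>0$, the monotonicity of $r^{-1-c}P$ gives $F_\infty>0$.

It remains to exclude $c=0$. In that case $g\le C\omega^{-7/10}$ on $(0,\infty)$. For the function $\omega^{-7/10}$ itself, $D(1)$ is finite. Indeed, $G_{\psi_1}$ is bounded, which handles $z\le4$. For $z>4$ it is at most
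\[
K_2\one_{\{z_-<1\}}+k\one_{\{x<1\}}+K_3\one_{\{w<1\}}.
\]
In the first and last terms, $z\le2y$ and $z$ ranges over an interval of length at most one for given $x,y$. All three terms are thus integrable by Lemma \ref{kernel}(a),(b). By scaling, our profile satisfies $D(r)\le Cr^{9/10}$.

But for $c=0$, \eqref{Plim} reads $D(r)=\int_0^r\omega g$. This forces $F_\infty=0$, so $g$ is integrable and $\Gamma$ is a finite measure. The functions $G_{\psi_r}$ are uniformly bounded and vanish when $r\ge2z$. Hence $D(r)\to0$, which contradicts $D(r)=\int_0^r\omega g$ and $g>0$.
\end{proof}

\subsection{Dimension four and higher}

We can now solve the eigenvalue problem.

\begin{theorem}\label{main}
Let $d\ge4$. There are an exponent
\[
\frac{d-1}2<\nu<\frac d2
\]
and a positive function $F\in C[0,\infty)\cap C^1(0,\infty)$ such that $\nu F+\omega F'=\mathcal C[F]$ for every $\omega>0$, with \eqref{coll} absolutely convergent. For some $F_\infty,\delta>0$,
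\[
F(\omega)=F_\infty\,\omega^{-\nu}\big(1+O(\omega^{-\delta})\big)\qquad\text{as }\omega\to\infty.
\]
Consequently \eqref{ansatz} is a solution of $\partial_tf=\mathcal C[f]$ which is bounded for each $t<T$. As $t\to T$ it satisfies $f(t,0)\to\infty$, while $f(t,\omega)\to\sqrt p\,F_\infty\omega^{-\nu}$ for every $\omega>0$.
\end{theorem}

\begin{proof}
Take $F$ and $c$ from Proposition \ref{limit}. Since $\sum_ju_j^2<\infty$, the averages of $u$ over $[q^j,q^{j+1}]$ tend to zero. Since $|\omega u'|\le C$, it follows that $u(\omega)\to0$. Lemma \ref{tail} applies, and we put $\nu=\gamma-c$. As $c<1/2$, we have $\int\omega^{-1/2}g<\infty$. Hence \eqref{coll} converges absolutely and equals $Q(g)$. The last statements follow from \eqref{ansatz}.
\end{proof}

\subsection{Dimension three}

\begin{theorem}\label{three}
Let $d=3$. There are $\nu\in(1,3/2]$ and a positive function $F\in C[0,\infty)\cap C^1(0,\infty)$, with $F\le C/(1+\omega)$, such that
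\[
\nu F+\omega F'=\lim_{L\to\infty}\mathcal C[F\one_{(0,L)}]\qquad\text{for every }\omega>0.
\]
Either $\limsup_{\omega\to\infty}\omega F(\omega)>0$, or all conclusions of Theorem \ref{main} hold for $\nu$ and $F$.
\end{theorem}

\begin{proof}
Take $F$ and $c$ from Proposition \ref{limit} and put $\nu=3/2-c$. The limit formula follows from dominated convergence in \eqref{split}. If $\omega F\to0$, we conclude as in Theorem \ref{main}.

It remains to exclude $c=1/2$. In that case $r^{-3/2}P(r)$ increases to some $\ell\in(0,\infty)$, and \eqref{Plim} gives $\int_1^\infty D(r)r^{-5/2}\,dr<\infty$. The functions $g_L=\sqrt L\,g(L\,\cdot)$ are bounded by $C\omega^{-1/2}$, and their second primitives converge to $\ell r^{3/2}$. So $g_L\to\frac34\ell\,\omega^{-1/2}$ weakly-$*$ on compact subsets of $(0,\infty)$. The function $D$ associated with $g_L$ is $L^{-3/2}D(Lr)$. Restricting its defining integral to a compact set of triples, we obtain
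\[
\liminf_{L\to\infty}\int_1^2L^{-3/2}D(Lr)\,dr>0.
\]
This contradicts the convergence of $\int_1^\infty D(r)r^{-5/2}\,dr$.
\end{proof}

{\sc Remark.} Identity \eqref{Plim} alone cannot exclude the first alternative. For $d=3$ and $g=M\omega^{-1/2}$, the function $D(r)$ is a finite positive multiple of $M^3r^{3/2}$. So this $g$ satisfies \eqref{Plim} for a suitable $M$ whenever $c<1/2$. For $d\ge4$ the same $g$ has $D\equiv\infty$, by Lemma \ref{kernel}(d).

\section{Discussion}

We have solved the eigenvalue problem \eqref{problem} for the full collision integral in every dimension $d\ge4$. The method of \cite{CF} supplies both the exponent and the positivity of the profile, with no need for an explicit approximate solution. The renewal condition serves two purposes. It makes the principal eigenvector unique, and it bounds the amplification rate. The sign of that rate then controls the tail.

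In dimension three, where the problem was first posed, the result is incomplete. We obtain a bounded positive profile of the equation in the sense of Theorem \ref{three}, but we have not proved that $\omega F(\omega)\to0$. By Lemma \ref{tail}, this is the only step missing for a solution of \eqref{problem}.

We do not address uniqueness or stability. Nor do we prove that $\nu$ differs from the Kolmogorov--Zakharov value $d/2-1/3$. The solutions in Theorem \ref{main} have infinite total mass, because of their tails. Whether they describe the blow-up of solutions with finite mass is a separate question.

\section{Appendix}

Here we compute $\Psi$ and prove Lemma \ref{kernel}. The resonant quadruples in \eqref{wke} are the vertices of rectangles, and the resonant measure is invariant under the symmetries of a rectangle. Let $\xi$ be the vertex of least frequency $x=|\xi|^2$. Write its neighbours as $\xi+le$ and $\xi+l'e'$, with $l,l'>0$ and $e,e'$ orthonormal. Up to a constant, the measure is $(ll')^{d-2}\,dl\,dl'\,de\,de'\,d\xi$.

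Put $\alpha=\xi\cdot e$. The frequency gap $A=l^2+2l\alpha>0$ determines
\[
l=\sqrt{\alpha^2+A}-\alpha,\qquad dl=\frac{dA}{2\sqrt{\alpha^2+A}},
\]
and likewise for $l'$ and $B$. Now average over the sphere $|\xi|^2=x$, using its invariance under reflections. Up to the constant absorbed in the time unit, we find $\Phi=x^{\gamma-1}\Psi$ with
\begin{gather*}
\Psi(x;A,B)=\big\langle W(x\theta_1^2,A)\,W(x\theta_2^2,B)\big\rangle,\\
W(s,A)=\sum_{0\le2j\le d-2}\binom{d-2}{2j}s^j(s+A)^{m-j}.
\end{gather*}
The brackets denote the mean over $\theta\in S^{d-1}$. For $d=3$ we have $W\equiv1$, and the lemma is immediate. Let $d\ge4$, so that $m\ge1/2$. Clearly
\begin{equation}\label{Wbounds}
A^m\le W(s,A)\le C(s+A)^m,\qquad|\nabla W|\le C(s+A)^{m-1}.
\end{equation}

The function $W$ is non-decreasing in $A$. Indeed, a term with $j>m$ occurs only for even $d$ and $j=(d-2)/2$. With $t=\sqrt{s+A}$, its sum with the preceding term is
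\[
s^{j-1}\Big(\binom{d-2}2t+\frac st\Big),
\]
which increases for $t^2\ge s$. Since $z-x\ge z-y$, we obtain $K_2\le K_1$. The rest of (a) follows from \eqref{Wbounds}, using $w\le x$ and $y\le z$ for $K_3$.

The first bound in (b) follows from (a) if $z\le3y$. If $z\ge3y$ and $s\le x$, then $W(s,z-x)-W(s,z-y)\le Cyz^{m-1}$, which gives the same bound.

Next, if $0\le s\le x$, $A,A'\ge0$ and $|A-A'|\le x$, then
\begin{equation}\label{Wholder}
|W(s,A')-A^m|\le Cx^{1/2}(x+A)^{m-1/2}.
\end{equation}
For $A\le2x$ both terms on the left are $O(x^m)$. For $A>2x$ we use the gradient bound and $W(0,A)=A^m$. Applying \eqref{Wholder} to both factors of $\Psi$ proves the estimate in (c), and positivity follows from \eqref{Wbounds}. It also gives
\begin{equation}\label{kholder}
|k(x,y,z)-k(0,y,z)|\le C(x/y)^{1/2}(yz)^{-1/2}.
\end{equation}
The left side is also at most $Cy^{1/2}z^{-3/2}$. The geometric mean of these two bounds completes (b).

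Finally,
\[
k(0,y,z)=\frac{y^m\big(z^m-(z-y)^m\big)}{(yz)^{\gamma-1}}.
\]
Since $m>0$, this equals $1/y$ at $z=y$. Continuity, homogeneity and \eqref{kholder} give (d).

\begin{thebibliography}{99}

\bibitem{BNV} M. Bonacini, B. Niethammer and J. J. L. Vel\'azquez, \emph{Self-similar gelling solutions for the coagulation equation with diagonal kernel}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019).

\bibitem{CF} \`A. Calsina and J. Z. Farkas, \emph{Positive steady states of evolution equations with finite dimensional nonlinearities}, SIAM J. Math. Anal. 46 (2014).

\bibitem{De} K. Deimling, \emph{Nonlinear Functional Analysis}, Springer, 1985.

\bibitem{DH} Y. Deng and Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).

\bibitem{EMR} M. Escobedo, S. Mischler and M. Rodriguez Ricard, \emph{On self-similarity and stationary problem for fragmentation and coagulation models}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005).

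\bibitem{EV} M. Escobedo and J. J. L. Vel\'azquez, \emph{On the theory of weak turbulence for the nonlinear Schr\"odinger equation}, Mem. Amer. Math. Soc. 238 (2015).

\bibitem{EV26} M. Escobedo and J. J. L. Vel\'azquez, \emph{On the onset of correlations in wave turbulence close to singularities}, arXiv:2605.02540.

\bibitem{FL} N. Fournier and Ph. Lauren\c{c}ot, \emph{Existence of self-similar solutions to Smoluchowski's coagulation equation}, Comm. Math. Phys. 256 (2005).

\bibitem{Gr} V. N. Grebenev, S. V. Nazarenko, S. B. Medvedev, I. V. Schwab and Yu. A. Chirkunov, \emph{Self-similar solution in the Leith model of turbulence: anomalous power law and asymptotic analysis}, J. Phys. A 47 (2014).

\bibitem{KV} A. H. M. Kierkels and J. J. L. Vel\'azquez, \emph{On the transfer of energy towards infinity in the theory of weak turbulence for the nonlinear Schr\"odinger equation}, J. Stat. Phys. 159 (2015).

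\bibitem{LLPR} R. Lacaze, P. Lallemand, Y. Pomeau and S. Rica, \emph{Dynamical formation of a Bose--Einstein condensate}, Physica D 152--153 (2001).

\bibitem{Lu} X. Lu, \emph{The Boltzmann equation for Bose--Einstein particles: condensation in finite time}, J. Stat. Phys. 150 (2013).

\bibitem{ST} D. V. Semikoz and I. I. Tkachev, \emph{Kinetics of Bose condensation}, Phys. Rev. Lett. 74 (1995).

\bibitem{SGMN} B. V. Semisalov, V. N. Grebenev, S. B. Medvedev and S. V. Nazarenko, \emph{Numerical analysis of a self-similar turbulent flow in Bose--Einstein condensates}, Commun. Nonlinear Sci. Numer. Simul. 102 (2021), 105903.

\bibitem{Sp} H. Spohn, \emph{Kinetics of the Bose--Einstein condensation}, Physica D 239 (2010).

\bibitem{StT} G. Staffilani and M.-B. Tran, \emph{Condensation and non-condensation times for 4-wave kinetic equations}, arXiv:2407.18533.

\bibitem{Sv} B. V. Svistunov, \emph{Highly nonequilibrium Bose condensation in a weakly interacting gas}, J. Moscow Phys. Soc. 1 (1991).

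\end{thebibliography}

\end{document}
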